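\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[in]{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{itheorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\ac}{\scriptstyle \text{\rm !`}}
\newcommand{\kk}{\Bbbk}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sD}{\mathsf{D}}
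\newcommand{\se}{\mathsf{e}}
\newcommand{\sv}{\mathsf{v}}
\newcommand{\sff}{\mathsf{f}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ed}{\mathrm{Ed}}
\newcommand{\In}{\mathrm{In}}
\newcommand{\Out}{\mathrm{Out}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[Enveloping operads with coefficients]{Enveloping operads with coefficients, Koszul duality,\\ and irrational Hilbert series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach an operad to a quadratic algebra equipped with a right and a left quadratic module, compute its Koszul dual, and determine exactly when it is Koszul. Dotsenko's two enveloping operads correspond to the free and the trivial right module. The criterion can be met by modules whose tensor product is very complicated. We deduce that, over any field, every sequence computable in linear space differs from the Hilbert function of a finitely generated Koszul algebra by a linear recurrent sequence. This disproves the rationality conjecture of Polishchuk and Positselski, and its analogue for operads.
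\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

A nonsymmetric operad becomes a weight graded associative algebra if one keeps only the composition in the first slot. In the opposite direction, Dotsenko \cite{Do} associated to an algebra $\cA$ two operads: $\cU_{\max}(\cA)$, where compositions in the other slots are free, and $\cU_{\min}(\cA)$, where they vanish. He proved that, for quadratic $\cA$, Koszul duality interchanges these constructions, and that each of them is Koszul exactly when $\cA$ is. For symmetric operads and twisted associative algebras, the corresponding theorem is due to M\'endez \cite{Me}.

\smallskip

We show that these theorems are the two extreme cases of a theorem with coefficients. A right $\cA$-module $\cL$ can govern the compositions in the other slots, and a left $\cA$-module $\cN$ can supply operations that end a chain of first-slot compositions. We call the presentations of $\cL$, $\cA$, $\cN$ a \emph{quadratic triple} $\sD$ (Definition \ref{def:triple}), and associate to it an operad $\cU(\sD)$ and a cooperad $\cU^c(\sD)$.

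\begin{itheorem}[Theorem \ref{th:main}]
Let $\sD$ be a quadratic triple, nonsymmetric or symmetric, with $\cL\ne0$.
\begin{itemize}
\item[(i)] The operad $\cU(\sD)$ is quadratic. If $\cN=0$, it is $\cU_{\max}(\cA)$ for $\cL=\cA$, and $\cU_{\min}(\cA)$ for $\cL=\kk$.
\item[(ii)] We have $\cU(\sD)^{\ac}=\cU^c(\sD^{\ac})$, the enveloping cooperad of the Koszul dual coalgebra and comodules.
\item[(iii)] The operad $\cU(\sD)$ is Koszul if and only if $\cA$ is Koszul, $\cL$ and $\cN$ have linear resolutions, and
 \[
\Tor^{\cA}_i(\cL,\cN)_j=0\quad\text{for }0<i<j .
 \]
\end{itemize}
\end{itheorem}

Thus the exchange of $\cU_{\max}$ and $\cU_{\min}$ is the exchange of the free and the trivial module under Koszul duality. The last condition in (iii) has no counterpart in \cite{Do,Me}. It leaves room for $\Tor$ along two lines, $i=0$ and $i=j$. The Hilbert series of $\cL$, $\cA$, $\cN$ determine the Euler characteristic, but not the contribution of each line.

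\smallskip

In \cite{Do}, enveloping operads served to transport known counterexamples from algebras to operads. Coefficients produce counterexamples that are new already for algebras. Polishchuk and Positselski \cite[Ch.~7, Conj.~1]{PP} conjectured that the Hilbert series $h_\Lambda$ of a finitely generated Koszul algebra $\Lambda$ is rational. Following an expectation of Khoroshkin and Piontkovski \cite{KP}, Laubie \cite[Conj.~3.1]{La} conjectured that the series of a finitely generated Koszul symmetric operad is differentially algebraic. Finitely presented algebras with irrational series have long been known \cite{Sh,An}, but as far as we know both conjectures have remained open. Both are false, by a wide margin.

\begin{itheorem}[Theorems \ref{th:space} and \ref{th:FP3}, Corollary \ref{cor:counter}]\leavevmode
\begin{itemize}
\item[(i)] Let $\kk$ be any field, and let $(\gamma_n)$ be a sequence of non-negative integers computable in space $O(n)$. There is a finitely generated Koszul $\kk$-algebra $\Lambda$ such that $h_\Lambda(t)-\sum\gamma_nt^n$ is rational.
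\item[(ii)] Let $\kk\subseteq\mathbb{R}$ or $\kk=\mathbb{C}$. Modulo rational functions, the Hilbert series of finitely generated Koszul algebras are exactly those of connected graded algebras $\Gamma$ with $\dim\Tor_i^\Gamma(\kk,\kk)<\infty$ for $i\le3$.
\item[(iii)] Over every field, there are a Koszul algebra and a binary Koszul operad, both finitely generated, whose series satisfy no algebraic differential equation.
\end{itemize}
\end{itheorem}

The class of algebras in (ii) has appeared before: Piontkovski \cite{Pi} extended to it the finiteness theorem of \cite{PP} for Hilbert series of Koszul algebras. We do not know whether (ii) holds in positive characteristic. Our examples have many generators, and say nothing about Laubie's finer conjecture on operads with one binary generator.

Several ingredients are borrowed. Splitting a bar complex into cubical complexes is standard \cite[Ch.~2]{PP}. The algebra of Section \ref{sec:periodic} is a variant, with a non-invertible twist, of a twisted Segre product \cite{HU}. The tour of a configuration tree in Lemma \ref{lem:paths} comes from Lange, McKenzie and Tapp \cite{LMT}, and Theorem \ref{th:FP3} uses the combinatorial Hodge decomposition.

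\section{Conventions and recollections}

\subsection{Algebras, modules, and operads}

We work over a field $\kk$ and follow \cite{LV} for operads and \cite{PP} for algebras. Collections are either all nonsymmetric (ns) or all symmetric. They may be homologically graded, with the Koszul sign rule, and $s$ denotes suspension. We write $\otimes$ and $\circ$ for the tensor product and the composition of collections, $\cI$ for the unit of $\circ$, and $\cY^+=\cI\otimes\cY$. Algebras are monoids for $\otimes$, and the index $n$ of the component $\cA(n)$ is its \emph{weight}.

A quadratic algebra or module is also graded by \emph{degree}: generators of the algebra have degree one, and generators of the module have degree zero. The letter $h$ denotes the Hilbert series for this grading, and $\Tor_i(-,-)_j$ is the part of degree $j$. A quadratic algebra or operad is Koszul if the homology of its bar complex is diagonal, that is, lies where every bar factor is a generator. A right module $\cL$ has a linear resolution if $\Tor_i(\cL,\kk)_j=0$ for $i\ne j$, and likewise for left modules. An algebra with a quadratic Gr\"obner basis is Koszul \cite[Ch.~4]{PP}.

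\subsection{Regular spaces and recognisable maps}\label{sec:automata}

A set of tuples of words of equal length is \emph{automatic} if it is a regular language over the product alphabet. Automatic relations are closed under Boolean operations and projections, hence under first-order definitions.

A \emph{regular space} $\kk^X$ is the sequence of spaces $\kk^{X_n}$, $n\ge1$, where $X_n$ is the set of words of length $n$ in a regular language $X$. Its dimension series is rational. Direct sums and termwise tensor products of regular spaces are regular. Let $\mathbb{K}$ be the Grothendieck ring of regular spaces up to automatic bijections of their bases.

The matrix entries of a sequence of maps $\kk^{X_n}\to\kk^{Y_n}$ form a noncommutative series whose variables are pairs of letters. We call the sequence \emph{recognisable} if this series is recognisable. We use the following facts \cite{BR}. Recognisable series include the characteristic series of regular languages. They are closed under linear combinations, the concatenation product, the Hadamard product, and removal of a first letter. Each lies in a finite-dimensional space stable under removal of first letters.

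Let $V$ be the span of an alphabet. By the last fact, finitely many recognisable sequences of endomorphisms of $V^{\otimes n}$ (taken to be zero for $n=0$) lie in a finite-dimensional space $W$ of sequences $q=(q(n))_{n\ge0}$ with a linear map
\begin{equation}\label{eq:psi}
\psi\colon W\to\End(V)\otimes W,\quad \psi(q)=q_{(1)}\otimes q_{(2)},\qquad\text{such that}\quad q(n+1)=q_{(1)}\otimes q_{(2)}(n).
\end{equation}
Here summation is implied, and we write $(\id\otimes\psi)\psi(q)=q_{(1)}\otimes q_{(2)}\otimes q_{(3)}$.

\section{Enveloping operads with coefficients}

\begin{definition}\label{def:triple}
A \emph{quadratic triple} $\sD$ consists of a space $E$, placed in weight zero, collections $\cV$ and $\cF$ with $\cV(0)=\cF(0)=\cF(1)=0$, and subcollections
 \[
\cK\subset E\otimes\cV,\qquad \cR\subset\cV\otimes\cV,\qquad \cJ\subset\cV\otimes\cF,\qquad \cQ\subset E\otimes\cF .
 \]
It defines an algebra, two modules, and a collection:
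 \[
\cA=T(\cV)/(\cR),\quad \cL=(E\otimes\cA)/\cK\cA,\quad \cN=(\cA\otimes\cF)/\cA\cJ,\quad \cM=(\cL\otimes_\cA\cN)/\cQ .
 \]
The \emph{dual triple} $\sD^{\ac}$ is $(E,s\cV,s\cF;\,s\cK,s^2\cR,s^2\cJ,s\cQ)$.
\end{definition}

Put $\cY_E(n)=\cY(n)\otimes E^{\otimes n}$, and consider the collection of generators
 \[
\cX=(\cV_E)^+\oplus\cF_E .
 \]
A generator coming from $\cV$ has one \emph{principal} slot, the one added by the shift; in the ns case it is the first slot. All other slots of generators are \emph{lateral}, and each lateral slot carries a factor $E$.

In a tree tensor with two vertices, the internal edge singles out two tensor factors. If the edge enters a principal slot, these are the labels of its two ends, giving $\cV\otimes\cV$ or $\cV\otimes\cF$. If it enters a lateral slot, they are the factor $E$ of that slot and the label of the upper vertex, giving $E\otimes\cV$ or $E\otimes\cF$. Replace these two factors by $\cR$, $\cJ$, $\cK$ or $\cQ$ respectively. Keep all other factors, the copies of $E$ being indexed by the lateral slots of the tree. This defines a subcollection $\cR_\sD\subset\mathcal{T}(\cX)^{(2)}$.

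\begin{definition}
The \emph{enveloping operad} $\cU(\sD)$ and the \emph{enveloping cooperad} $\cU^c(\sD)$ are the quadratic operad and cooperad with quadratic data $(\cX,\cR_\sD)$.
\end{definition}

\begin{example}\label{ex:minmax}
Let $E=\kk$ and $\cF=0$. If $\cK=0$, then $\cL=\cA$, and the only relations are those of $\cA$, written with $\circ_1$. This operad is $\cU_{\max}(\cA)$. If $\cK=\cV$, then $\cL=\kk$, all lateral compositions vanish, and we obtain $\cU_{\min}(\cA)$. Every other $\cK\subset\cV$ gives an operad between these two.
\end{example}

To describe $\cU(\sD)$, we use words in the letters $\se,\sv,\sff$, which stand for $E,\cV,\cF$. Let $W_w$ be the tensor product corresponding to a word $w$. The words $\sv^j$, $\sv^j\sff$, $\se\sv^j$, $\se\sv^j\sff$ with $j\ge0$ are called \emph{admissible}. Each gap $g$ between two adjacent letters of an admissible word gives a subcollection $X_g\subset W_w$, obtained by inserting $\cK$, $\cR$, $\cJ$ or $\cQ$ at that gap. The quotients $W_w/\sum_gX_g$ are the degree $j$ parts of $\cA$, $\cN$, $\cL$, $\cM$ respectively.

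Now cut a tree tensor at all its lateral slots, giving the factor $E$ of each slot to the piece above it. We call the pieces \emph{spines}. Each spine $\sigma$, read away from the root, spells an admissible word $w_\sigma$. The word begins with $\se$ unless $\sigma$ is the root spine, and $\sigma$ ends in a leaf unless the word ends with $\sff$. The spines are the nodes of a rooted tree, in which the children of $\sigma$ correspond to its $n_\sigma$ lateral slots.

This tree, together with the words $w_\sigma$, is the \emph{shape} of the tree tensor. A shape does not record how the children of a spine are distributed among its letters. In the ns case shapes are planar. In the symmetric case their leaves are labelled, so they have no automorphisms, and $W_{w_\sigma}(n_\sigma)$ below means the value of $W_{w_\sigma}$ on the set of children of $\sigma$.

\begin{proposition}\label{prop:shapes}
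The free operad $\mathcal{T}(\cX)$ and the ideal generated by $\cR_\sD$ are direct sums over shapes. The summand of $\mathcal{T}(\cX)$ of a given shape is $\bigotimes_\sigma W_{w_\sigma}(n_\sigma)$. The internal edges of its tree tensors correspond to the gaps of the words $w_\sigma$, and the relations at an edge are given by $X_g$ in the corresponding factor. Consequently
\begin{equation}\label{eq:coll}
\cU(\sD)\cong(\cA\circ\cY)^+\oplus(\cN\circ\cY),\qquad\text{where}\quad \cY\cong(\cL\circ\cY)^+\oplus(\cM\circ\cY).
\end{equation}
\end{proposition}

\begin{proof}
Summing over all distributions of the children of $\sigma$ among its letters gives $W_{w_\sigma}(n_\sigma)$, by the definition of the tensor product of collections. Principal edges are the gaps $\sv\sv$ and $\sv\sff$, and lateral edges are the gaps $\se\sv$ and $\se\sff$. A relation changes two adjacent factors of one spine and preserves the set of lateral slots of that spine, so it preserves the shape. Hence the quotient can be taken spine by spine. Separating the root spine gives \eqref{eq:coll}, where $\cY$ collects everything that can sit in a lateral slot.
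\end{proof}

\section{Coefficients and Koszul duality}

We call a triple \emph{Koszul} if $\cA$ is Koszul, $\cL$ and $\cN$ have linear resolutions, and $\Tor_i^\cA(\cL,\cN)_j=0$ for $0<i<j$. The last condition does not follow from the others: it fails for $\cA=\kk[x,y]$ and $\cL=\cN=\cA/(y)$.

For an admissible word $w$, consider the complex
 \[
C(w)=\bigoplus_{I\subset\{\text{gaps of }w\}}W_w\Big/\sum_{g\notin I}X_g .
 \]
The summand $I$ has degree $|I|$, and the differential is the alternating sum of the projections that remove one gap from $I$. We call $w$ \emph{pure} if $C(w)$ has homology only in its top degree.

\begin{lemma}\label{lem:pure}
A triple is Koszul if and only if all admissible words are pure.
\end{lemma}

\begin{proof}
Think of $I$ as the set of positions of bars. Then $C(\sv^j)$ for $j\ge1$, $C(\se\sv^j)$ and $C(\sv^j\sff)$ are the degree $j$ parts of normalised bar complexes. Their $r$-th homology is $\Tor_{r+1}(\kk,\kk)_j$, $\Tor_r(\cL,\kk)_j$ and $\Tor_r(\kk,\cN)_j$ respectively. Purity of these words is therefore equivalent to the first three conditions.

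For $j\ge1$, the complex $C(\se\sv^j\sff)$ is the degree $j$ part of the two-sided bar complex $\mathsf{B}(\cL,\cA,\cN)$, augmented by its map onto $\cL\otimes_\cA\cN$. It is exact in degrees $0$ and $1$, and has homology $\Tor_i(\cL,\cN)_j$ in degree $i+1$ for $i\ge1$. Its top degree is $j+1$, so purity is the last condition. Finally, $\se\sff$ is always pure, since its complex is a surjection.
\end{proof}

Let $\Lambda(\sD)$ be the quadratic algebra generated by $E\oplus\cV\oplus\cF$, all in degree one, with relations $\cK$, $\cR$, $\cJ$, $\cQ$ and all products of the remaining five types $\se\se$, $\sv\se$, $\sff\se$, $\sff\sv$, $\sff\sff$. It is the direct sum of $\cA$, $\cL$, $\cN$ and $\cM$. For a ns triple with finite-dimensional generators, we may forget the weights and obtain an ordinary quadratic algebra with
\begin{equation}\label{eq:hLambda}
h_{\Lambda(\sD)}=h_\cA+t\,h_\cL+t\,h_\cN+t^2h_\cM .
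\end{equation}

\begin{theorem}\label{th:main}
Let $\sD$ be a ns or symmetric quadratic triple with $E\ne0$.
\begin{itemize}
\item[(i)] The quadratic operad $\cU(\sD)$ has the underlying collection \eqref{eq:coll}. It specialises to $\cU_{\max}(\cA)$ and $\cU_{\min}(\cA)$ as in Example \ref{ex:minmax}.
\item[(ii)] We have $\cU(\sD)^{\ac}=\cU^c(\sD^{\ac})$. Its underlying collection is given by \eqref{eq:coll} with $\cA,\cL,\cN,\cM$ replaced by $\cA^{\ac},\cL^{\ac},\cN^{\ac},\cM^{\ac}$, the sums of the intersections $\bigcap_gX_g$ for $\sD^{\ac}$ over admissible words of the respective type.
\item[(iii)] The following are equivalent: the operad $\cU(\sD)$ is Koszul; the triple $\sD$ is Koszul; the algebra $\Lambda(\sD)$ is Koszul.
\end{itemize}
\end{theorem}

\begin{proof}
Part (i) has been proved. For (ii), each generator contains exactly one factor from $\cV$ or $\cF$, so the quadratic data of $\sD^{\ac}$ are $(s\cX,s^2\cR_\sD)$. A quadratic cooperad is the intersection, over the internal edges, of the subspaces given by its corelations. By Proposition \ref{prop:shapes}, this intersection can be taken spine by spine.

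For (iii), an element of the bar complex of $\cU(\sD)$ is represented by a tree tensor in $\cX$ together with a set $I$ of internal edges, those that separate bar factors. It is taken modulo the relations at the edges outside $I$, and the differential removes edges from $I$. By Proposition \ref{prop:shapes}, the bar complex is a direct sum over shapes, and up to a shift the summand of a shape is
\begin{equation}\label{eq:bar}
\bigotimes_\sigma C(w_\sigma)(n_\sigma).
\end{equation}
(Signs cause no difficulty: any two choices of signs that make the faces of a cube anticommute give isomorphic complexes.) The diagonal is the part where $I$ contains all edges. If $\sD$ is Koszul, Lemma \ref{lem:pure} and the K\"unneth formula show that $\cU(\sD)$ is Koszul.

Conversely, suppose that $C(w)(n)$ has homology below its top degree. If $w$ does not begin with $\se$, use it as a root spine with $n$ children, all of type $\se$. Otherwise $w$ contains $\sv$ or $\sff$, so there is a nonzero generator, and every generator has a lateral slot. Take a one-letter root spine, put $w$ into one of its slots, and fill all remaining slots with spines of type $\se$. In both cases the other factors of \eqref{eq:bar} are nonzero complexes concentrated in degree zero. Hence $\cU(\sD)$ is not Koszul.

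Finally, the bar complex of $\Lambda(\sD)$ is a direct sum over all words in $\se,\sv,\sff$. A gap of one of the five remaining types must carry a bar, and removing that bar gives zero. So the summand of a word is, up to a shift, the tensor product of the complexes $C(w)$ of its maximal admissible subwords. Thus $\Lambda(\sD)$ is Koszul if and only if all admissible words are pure.
\end{proof}

For $E=\kk$ and $\cF=0$, the choice $\cK=0$ gives $\cL^{\ac}=\kk$, and the choice $\cK=\cV$ gives $\cL^{\ac}=\cA^{\ac}$. Part (ii) then says that $\cU_{\max}(\cA)^{\ac}=\cU^c_{\min}(\cA^{\ac})$ and $\cU_{\min}(\cA)^{\ac}=\cU^c_{\max}(\cA^{\ac})$. In both cases the triple is Koszul exactly when $\cA$ is, and we recover the theorems of \cite{Do,Me}.

\section{Koszul triples from periodic complexes}\label{sec:periodic}

From now on, triples are ns, lie in homological degree zero, and have finite-dimensional generators, with $\cV$ in weight one, $\cF$ in weight two, and $\cQ=0$. So we are dealing with ordinary graded algebras and modules, and $\cU(\sD)$ is binary. Our aim is to arrange that $\Tor(\cL,\cN)$ in degree $n$ is computed by $n+1$ consecutive terms of a prescribed exact periodic complex.

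\begin{proposition}\label{prop:realise}
For $\eps=\pm$, let
 \[
K^\eps\colon\quad K_2^\eps\xrightarrow{\,b^\eps\,}K_1^\eps\xrightarrow{\,a^\eps\,}K_0^\eps
 \]
be complexes of regular spaces, and let $c^\eps\colon K_2^\eps\to K_0^{-\eps}$ be maps. Suppose that all six maps are recognisable, and that
\begin{itemize}
\item[(a)] $H_1(K^\eps)=0$;
\item[(b)] $c^\eps$ induces an isomorphism $H_2(K^\eps)\to H_0(K^{-\eps})$;
\item[(c)] the class $\chi(K^\eps)=[K_2^\eps]-[K_1^\eps]+[K_0^\eps]\in\mathbb{K}$ does not depend on $\eps$.
\end{itemize}
Then there is a Koszul triple for which $h_\cA$, $h_\cL$, $h_\cN$ and $h_\cM-\sum_n\dim H_0(K^+)_n\,t^n$ are rational.
\end{proposition}

\begin{proof}
\emph{Step 1: padding.} We first reduce to the case where all six terms equal $V^{\otimes n}$. Place
 \[
(G_1,\dots,G_6)=(K_2^+,K_1^+,K_0^+,K_2^-,K_1^-,K_0^-)
 \]
at the vertices of a hexagon; the six maps run along its edges. A \emph{move} adds to two adjacent terms two regular spaces related by an automatic bijection, and extends the map between them by that bijection. Moves preserve (a)--(c), and change the series of $H_0(K^+)$ by a rational function.

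By (c), after one move there is an automatic bijection $G_1\oplus G_3\oplus G_5\cong G_2\oplus G_4\oplus G_6$. Use disjoint alphabets for the $G_j$, and let $V$ be spanned by their union. Then $V^{\otimes n}=G_1\oplus\dots\oplus G_6\oplus J$ with $J$ regular, and we must add to each vertex $i$ the space $J$ and all $G_j$ with $j\ne i$. Add $J$ along three disjoint edges. For odd $j$, the four vertices other than $j$ and $2$ are covered by two disjoint edges; add $G_j$ along those. For even $j$, do the same with the vertices other than $j$ and $1$. It remains to add $G_1\oplus G_3\oplus G_5$ at vertex $2$ and $G_2\oplus G_4\oplus G_6$ at vertex $1$, which is one more move. Put $d=\dim V$.

\smallskip
\emph{Step 2: a periodic complex.} Define
 \[
D^\eps=\begin{pmatrix}0&0&0\\ c^{-\eps}&0&a^\eps\\ b^{-\eps}&0&0\end{pmatrix}\colon\
K_2^{-\eps}\oplus K_0^{-\eps}\oplus K_1^\eps\longrightarrow K_2^\eps\oplus K_0^\eps\oplus K_1^{-\eps}.
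 \]
Injectivity in (b) gives $\ker D^\eps=K_0^{-\eps}\oplus\ker a^\eps$, and surjectivity gives $\im D^{-\eps}=K_0^{-\eps}\oplus\im b^\eps$. By (a), these spaces coincide. Since $D^\eps$ and $a^\eps$ are square matrices, for words of length $n\ge1$ we obtain
\begin{equation}\label{eq:coker}
\dim\coker D^\eps=d^n+\dim H_0(K^\eps)_n,\qquad \dim\coker D^++\dim\coker D^-=3d^n .
\end{equation}

Let $W_1$ and $W_2$ be two copies of a space as in \eqref{eq:psi} containing the six maps. We regard $a^\pm,c^\pm$ as elements of $W_1$, and $b^\pm$ as elements of $W_2$. Let $R_W\subset W_1\otimes W_2$ be the kernel of the map $q\otimes r\mapsto(q(n)r(n))_{n\ge0}$. Computed in the tensor algebra, the matrix $D^\eps D^{-\eps}$ has only one possibly nonzero entry, namely $a^\eps\otimes b^\eps\in R_W$.

\smallskip
\emph{Step 3: the algebra.} Let $\Sigma=\{p_1,p_2,p_3\}$, and define $\nu\colon\Sigma\to\Sigma$ by $\nu(p_1)=\nu(p_2)=p_3$, $\nu(p_3)=p_1$. Put
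 \[
G=\kk\Sigma\oplus\kk z\oplus W_1\oplus W_2 .
 \]
Attach the zero sequence to each element of $\Sigma$ and the identity sequence to $z$, and set $\psi(p)=\id\otimes p$ for $p\in\Sigma\cup\{z\}$. Then \eqref{eq:psi} holds on all of $G$. Let $R_G\subset G\otimes G$ be spanned by $R_W$ and the elements
 \[
\nu(p)\otimes p,\quad z\otimes p-p\otimes z\quad(p\in\Sigma),\qquad q\otimes p-p\otimes q\quad(q\in W_1\oplus W_2,\ p\in\Sigma\cup\{z\}).
 \]
Every $\rho=\sum g\otimes h\in R_G$ satisfies
\begin{equation}\label{eq:stable}
\sum g(n)h(n)=0\ \text{ for all }n,\qquad \sum g_{(1)}h_{(1)}\otimes(g_{(2)}\otimes h_{(2)})\in\End(V)\otimes R_G .
\end{equation}
This is clear for the listed elements. For $\rho\in R_W$, the first property and \eqref{eq:psi} show that the second expression lies in $\End(V)\otimes R_W$.

Let $\cA$ have generators $[g,v]=g\otimes v\in G\otimes V$ and relations
 \[
\rho[u,v]:=\sum[g,h_{(1)}u]\,[h_{(2)},v]=0,\qquad \rho=\sum g\otimes h\in R_G,\quad u,v\in V .
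 \]
Explicitly, these are
\begin{itemize}
\item[(R1)] $[\nu(p),u][p,v]=0$ for $p\in\Sigma$;
\item[(R2)] $[z,u][p,v]=[p,u][z,v]$ for $p\in\Sigma$;
\item[(R3)] $[q,u][p,v]=[p,q_{(1)}u][q_{(2)},v]$ for $q\in W_1\oplus W_2$ and $p\in\Sigma\cup\{z\}$;
\item[(R4)] $\rho[u,v]=0$ for $\rho\in R_W$.
\end{itemize}
Choose bases of $V$, $W_1$, $W_2$, and a degree-lexicographic order in which $\Sigma$-letters precede $z$-letters, which precede $W$-letters. The leading words of (R1)--(R3) are their left-hand sides. Put the relations (R4) in echelon form. Their leading words consist of a $W_1$-letter followed by a $W_2$-letter, so they do not overlap each other.

The overlaps are thus of types (R1,R1), (R2,R1), (R3,R1), (R3,R2) and (R4,R3). In the first three cases, both reductions give zero. In the fourth, both reductions of $[q,u][z,v][p,w]$ give $[p,q_{(1)}u][z,q_{(2)}v][q_{(3)},w]$. In the fifth, applying (R3) twice to each term of $\rho[u,v][p,w]$ gives
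 \[
\sum[p,g_{(1)}h_{(1)}u]\,(g_{(2)}\otimes h_{(2)})[v,w],
 \]
which reduces to zero by \eqref{eq:stable} and (R4). So the relations form a quadratic Gr\"obner basis, $\cA$ is Koszul, and $h_\cA$ is rational. The normal words are the products $\beta\zeta\omega$, where $\beta$ is a word in $\Sigma$-letters avoiding (R1), $\zeta$ is any word in $z$-letters, and $\omega$ is a normal word in $W$-letters.

\smallskip
\emph{Step 4: the left module.} Let $\cN=\bigoplus_{n\ge0}V^{\otimes n}$, with the action
 \[
[g,v]\cdot m=g(n+1)(v\otimes m),\qquad m\in V^{\otimes n}.
 \]
The element $\rho[u,v]$ sends $m$ to $\sum g(n+2)h(n+2)(u\otimes v\otimes m)=0$, so this is an $\cA$-module. It is generated by $f=1\in V^{\otimes0}$, which satisfies
\begin{equation}\label{eq:N}
[g,v]f=[z,g(1)v]f\qquad(g\in\kk\Sigma\oplus W_1\oplus W_2).
\end{equation}
Change the order so that $z$-letters precede $\Sigma$-letters. The normal words of $\cA$ become $\zeta\beta\omega$. Their number is unchanged, so we still have a Gr\"obner basis. Taking the left-hand sides of \eqref{eq:N} as leading words, the normal words ending in $f$ are the words $\zeta f$, and these map to a basis of $\cN$.

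Hence \eqref{eq:N} is a presentation of $\cN$, and the algebra $\cA\oplus\cN$ (the algebra $\Lambda$ of a triple with $E=0$) has a quadratic Gr\"obner basis. It is therefore Koszul. The complexes $C(\sv^j\sff)$ are summands of its bar complex, so $\cN$ has a linear resolution. Clearly $h_\cN=1/(1-dt)$.

\smallskip
\emph{Step 5: the right module.} For $g\in G$, define maps of right modules $\theta_g\colon V^{\otimes i}\otimes\cA\to V^{\otimes(i-1)}\otimes\cA$ by
 \[
\theta_g(v\otimes\alpha)=[g,v]\alpha\quad(i=1),\qquad \theta_g(u\otimes\xi)=g_{(1)}u\otimes\theta_{g_{(2)}}(\xi)\quad(i>1).
 \]
For every $\sum g\otimes h\in R_G$, we have $\sum\theta_g\theta_h=0$. For $i=2$ this is the definition of $\cA$, and for larger $i$ it follows by induction from \eqref{eq:stable}.

Let $P_i=\bigoplus_{p\in\Sigma}P_{i,p}$ for $i\ge0$, where $P_{i,p}=\kk^3\otimes V^{\otimes i}\otimes\cA$ is generated in degree $i$. Put $\eps(p_1)=\eps(p_2)=+$, $\eps(p_3)=-$, and $\eps(p,i)=(-1)^{i-1}\eps(p)$. Define
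 \[
\partial'=\theta_p\colon P_{i,p}\to P_{i-1,\nu(p)},\qquad \partial''=\theta(D^{\eps(p,i)})\colon P_{i,p}\to P_{i-1,p},
 \]
where $\theta$ is applied to each matrix entry. We have $\partial'^2=0$ because $\nu(p)\otimes p\in R_G$, and $\partial''^2=0$ by the last sentence of Step 2. The two maps commute, because $q\otimes p-p\otimes q\in R_G$ and $\eps(\nu(p),i-1)=\eps(p,i)$. So $\partial=\partial'+(-1)^i\partial''$ is a differential.

The complex $(P,\partial')$ is exact in positive degrees. Indeed, use the basis of normal words $\alpha=\beta\zeta\omega$. The map $\partial'$ sends the basis vector $e\otimes v_1\cdots v_i\otimes\alpha\in P_{i,p}$ to $e\otimes v_1\cdots v_{i-1}\otimes[p,v_i]\alpha$. This is either zero or a basis vector, and different basis vectors have different nonzero images. It is zero precisely when $\alpha=[p',v]\alpha'$ with $\nu(p')=p$. In that case the original vector is the image of $e\otimes v_1\cdots v_iv\otimes\alpha'\in P_{i+1,p'}$.

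Now grade $\cA$ by the number of $\Sigma$-letters. The map $\partial'$ raises this number by one, and $\partial''$ preserves it. The top component of a $\partial$-cycle is thus a $\partial'$-cycle, and can be removed by subtracting a $\partial$-boundary. By induction, $(P,\partial)$ is exact in positive degrees as well. It is a linear resolution of the quadratic module $\cL=\coker(P_1\to P_0)$, and $h_\cL=9h_\cA/(1+dt)$.

\smallskip
\emph{Step 6: the Tor condition.} After tensoring with $\cN$, the map $\theta_g$ acts on $V^{\otimes i}\otimes V^{\otimes(n-i)}$ as $g(n)$; this follows from \eqref{eq:psi} by induction on $i$. In particular, $\partial'$ becomes zero. The degree $n$ part of $P\otimes_\cA\cN$ is therefore, up to signs, the direct sum over $p\in\Sigma$ of the complexes
 \[
\kk^3\otimes V^{\otimes n}\longrightarrow\cdots\xrightarrow{\,D^{-\eps(p)}\,}\kk^3\otimes V^{\otimes n}\xrightarrow{\,D^{\eps(p)}\,}\kk^3\otimes V^{\otimes n},
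 \]
placed in homological degrees $n,\dots,0$. By Step 2, we have $\Tor_i(\cL,\cN)_n=0$ for $0<i<n$, so the triple is Koszul. Finally, \eqref{eq:coker} gives, for $n\ge1$,
 \[
\dim\cM_n=2\dim\coker D^++\dim\coker D^-=4d^n+\dim H_0(K^+)_n .\qedhere
 \]
\end{proof}

\section{Counterexamples to the rationality conjectures}

\subsection{Sequences computable in linear space}

A sequence $(\gamma_n)$ of non-negative integers is \emph{computable in linear space} if a deterministic Turing machine, given $n$, writes the binary expansion of $\gamma_n$ using $O(n)$ cells, the output included.

\begin{lemma}\label{lem:paths}
For such a sequence, there are a regular language $\Omega$ and an automatic relation $\Ed$ on it that make each $\Omega_n$ a disjoint union of directed paths, together with regular sets $S$ of initial vertices and $T^+$ of terminal vertices, such that exactly $\gamma_n$ of the paths in $\Omega_n$ run from $S$ to $T^+$.
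\end{lemma}

\begin{proof}
Choose $C$ with $\gamma_n\le C^n$ for all $n\ge1$. Some deterministic machine, halting on all inputs, accepts exactly those words of length $n$ in the digits $0,\dots,C-1$ whose value is less than $\gamma_n$. By enlarging its alphabet, we may assume that it uses only the $n$ cells of its input and keeps a read-only copy of the input. Its configurations form a regular language over an alphabet $\Delta$, and the one-step map $x\mapsto x'$ is automatic. We put $x'=x$ when no step is possible.

Form a forest whose vertices are the pairs $(x,i)$, where $x$ is a configuration of length $n$ and $0\le i<|\Delta|^n$ is written with $n$ digits. The parent of $(x,i)$ is $(x',i+1)$, unless $i$ is maximal, in which case $(x,i)$ is a root. Call $(x,0)$ \emph{marked} if $x$ is an initial configuration. The stored input is constant on each tree, so a tree contains at most one marked vertex. If it contains one, its root carries the halting configuration for that input.

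Order siblings lexicographically, and let $\Omega$ consist of the symbols $(v,\downarrow)$ and $(v,\uparrow)$ for all vertices $v$. Draw an edge from $(v,\downarrow)$ to $(\text{first child of }v,\downarrow)$, or to $(v,\uparrow)$ if $v$ has no children. If $v$ is not a root, draw an edge from $(v,\uparrow)$ to $(\text{next sibling of }v,\downarrow)$, or to $(\text{parent of }v,\uparrow)$ if there is no next sibling. This depth-first tour turns each tree into one path, ending at $(\text{root},\uparrow)$.

Let $S$ consist of the $(v,\uparrow)$ with $v$ marked, and delete the edges entering $S$. Let $T^+$ consist of the $(v,\uparrow)$ with $v$ an accepting root. Paths from $S$ to $T^+$ now correspond to accepted inputs. All sets involved are first-order definable from automatic relations.
\end{proof}

\begin{theorem}\label{th:space}
Let $\kk$ be any field, and let $(\gamma_n)$ be computable in linear space. There is a Koszul triple for which $h_\cA$, $h_\cL$, $h_\cN$ and $h_\cM-\sum\gamma_nt^n$ are rational. There is also a finitely generated Koszul algebra $\Lambda$ for which $h_\Lambda-\sum\gamma_nt^n$ is rational.
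\end{theorem}

\begin{proof}
The second claim follows from the first, applied to $(\gamma_{n+2})$, by Theorem \ref{th:main}(iii) and \eqref{eq:hLambda}. To prove the first, we build complexes as in Proposition \ref{prop:realise} from the graph of Lemma \ref{lem:paths}. Let $\In$ and $\Out$ be the sets of all initial and all terminal vertices, and put $S'=\In\setminus S$ and $T^-=\Out\setminus T^+$. We write $1_I$ and $1_y$ for the characteristic functions of a path $I$ and of a vertex $y$.

\smallskip
\emph{Cochains.} For $U\subset\In$ and $U'\subset\Out$, let $C(U,U')$ be the complex
 \[
\kk^\Omega\longrightarrow\kk^{\Ed}\oplus\kk^U\oplus\kk^{U'},\qquad f\longmapsto(\delta f,f|_U,f|_{U'}),
 \]
in cohomological degrees $0$ and $1$, where $\delta f=f_{\mathrm{head}}-f_{\mathrm{tail}}$. Its $H^0$ has a basis of functions $1_I$, for the paths $I$ that start outside $U$ and end outside $U'$. For $y\in U'$, the vector $1_y\in\kk^{U'}$ is a coboundary unless the path ending at $y$ starts in $U$. The classes of the remaining vectors $1_y$ form a basis of $H^1$.

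Put $Q^\eps=C(S,\varnothing)\otimes C(\varnothing,T^\eps)$. By the K\"unneth formula, its cohomology lies in degree zero. It has the basis $1_I\otimes1_J$, where $I$ starts in $S'$ and $J$ ends in $T^{-\eps}$. The cup product $\mu\colon Q^\eps\to C(S,T^\eps)$ is zero in degree two, and is otherwise given by
\begin{gather*}
\mu(f\otimes g)=fg,\qquad \mu((\phi,\alpha)\otimes g)=(\phi\,g_{\mathrm{head}},\ \alpha\,g|_S,\ 0),\\
\mu(f\otimes(\phi,\beta))=(f_{\mathrm{tail}}\,\phi,\ 0,\ f|_{T^\eps}\,\beta).
\end{gather*}
It is a chain map by the Leibniz rule. It sends $1_I\otimes1_I$ to $1_I$, and $1_I\otimes1_J$ to zero for $I\ne J$, so it is surjective on $H^0$. Hence its cone is a three-term complex with no middle homology. The homology at the left end has the basis $1_I\otimes1_J$ with $I\ne J$, and the homology at the right end is $H^1(C(S,T^\eps))$.

We also need the map
 \[
\zeta\colon Z_0^\eps=\kk^{\Omega\times T^{-\eps}}\longrightarrow Z_1^\eps=\kk^{\Ed\times T^{-\eps}}\oplus\kk^{\{(x,y)\in\Out\times T^{-\eps}\,:\,x\ne y\}}
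 \]
whose components are $\delta\otimes\id$ and restriction. It is surjective. Its kernel has the basis $1_J\otimes1_y$, where $y\in T^{-\eps}$ and $J$ is the path ending at $y$.

\smallskip
\emph{The complexes.} Let $K^\eps$ be the cone of $\mu$, with extra summands on which the differential is zero:
\begin{align*}
K_2^\eps&=(Q^\eps)^0\oplus Z_0^\eps,\\
K_1^\eps&=(Q^\eps)^1\oplus C^0(S,T^\eps),\\
K_0^\eps&=(Q^\eps)^2\oplus C^1(S,T^\eps)\oplus Z_1^{-\eps}\oplus\kk^{S'\times T^\eps}.
\end{align*}
Condition (a) holds by the above. For $F\in(Q^\eps)^0=\kk^{\Omega\times\Omega}$ and $F'\in Z_0^\eps$, put
 \[
c^\eps(F,F')=\Bigl(0,\ \sum_{y\in T^{-\eps}}F'(y,y)\,1_y,\ \zeta F',\ F|_{S'\times T^{-\eps}}+F'|_{S'\times T^{-\eps}}\Bigr)\in K_0^{-\eps}.
 \]
The matrix of each of our maps is an integer combination of characteristic functions of automatic relations, so all the maps are recognisable.

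To check (b), note that
 \[
H_0(K^{-\eps})=H^1(C(S,T^{-\eps}))\oplus Z_1^\eps\oplus\kk^{S'\times T^{-\eps}}.
 \]
The space $H_2(K^\eps)$ maps onto the middle summand. The kernel of that map has a basis of two kinds of vectors, whose images in the other two summands are as follows.
\begin{itemize}
\item A vector $1_I\otimes1_J$ with $I\ne J$ goes to the basis vector indexed by the pair (start of $I$, end of $J$). This gives each pair in $S'\times T^{-\eps}$ lying on two different paths exactly once.
\item A vector $1_J\otimes1_y$ goes to the basis vector indexed by (start of $J$, $y$) if $J$ starts in $S'$, and to the basis class $1_y\in H^1(C(S,T^{-\eps}))$ if $J$ starts in $S$.
\end{itemize}
So a basis is mapped bijectively onto a basis, which proves (b).

For (c), taking heads and tails of edges gives $[\Omega]-[\Ed]=[\In]=[\Out]$ in $\mathbb{K}$. Consequently
 \[
\chi(Q^\eps)=[S'][T^{-\eps}],\qquad \chi(C(S,T^\eps))=[S']-[T^\eps],\qquad [Z_0^\eps]=[Z_1^\eps]+[T^{-\eps}].
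 \]
Therefore $\chi(K^\eps)=([S']+1)([T^+]+[T^-])-[S']+[Z_1^+]+[Z_1^-]$, which does not depend on $\eps$.

Finally, $H_0(K^+)$ is the sum of a regular space and $H^1(C(S,T^+))$, and the latter has dimension $\gamma_n$. Proposition \ref{prop:realise} completes the proof.
\end{proof}

\subsection{Hilbert series of Koszul algebras in characteristic zero}

\begin{theorem}\label{th:FP3}
Let $\kk\subseteq\mathbb{R}$ or $\kk=\mathbb{C}$, and let $\Gamma$ be a connected graded algebra with $\Tor_i^\Gamma(\kk,\kk)$ finite-dimensional for $i\le3$. There is a finitely generated Koszul algebra $\Lambda$ for which $h_\Lambda-h_\Gamma$ is rational.
\end{theorem}

Every finitely generated Koszul algebra satisfies the hypothesis, so the two classes have the same Hilbert series modulo rational functions.

\begin{proof}
The algebra $\Gamma$ has a minimal model $(T(Y),\partial)$, whose generators of homological degree $i$ form a copy of the graded space $\Tor_{i+1}^\Gamma(\kk,\kk)$; see \cite{BL,LV}. Its part in homological degrees at most two is a complex $C_2\to C_1\to C_0$ with $H_1=0$ and $H_0=\Gamma$. This part involves only finitely many generators.

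Choose a homogeneous basis of these generators, and encode a basis element $y$ of internal degree $j$ by the word $y\#^{j-1}$, where $\#$ is a new letter. Internal degree becomes word length, and each $C_i$ becomes a regular space. The differential is a sum of terms of the following form: copy a prefix, with the sign of its homological degree; replace the code of some $y$ by the code of $\partial y$; copy the suffix. Its matrix is thus a finite sum of concatenation products of recognisable series, restricted to a regular language, and so is recognisable. Discard the words of length at most two, and merge the first three letters of every other word into one letter. This preserves regularity and recognisability, and now $H_0$ in length $n$ is $\Gamma_{n+2}$.

Let $K^+$ be this complex, and let $K^-$ be the complex $C_0\to C_1\to C_2$ whose differential $\partial^*$ is the conjugate transpose of $\partial$. Take for $c^+$ and $c^-$ the identity maps of $C_2$ and $C_0$. Conditions (a) and (c) are clear. Condition (b) follows from the orthogonal decompositions
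 \[
C_2=\ker\partial\oplus\im\partial^*,\qquad C_0=\ker\partial^*\oplus\im\partial .
 \]
Now apply Proposition \ref{prop:realise}, Theorem \ref{th:main}(iii) and \eqref{eq:hLambda}.
\end{proof}

\subsection{Koszulness does not imply differential algebraicity}

By a theorem of Moore \cite{Mo} (see also \cite{Ma}), the series $\sum_{j\ge0}t^{2^j}$ satisfies no algebraic differential equation over $\mathbb{C}(t)$. Its coefficients are computable in linear space. Recall that differentially algebraic series are closed under field operations, algebraic extensions, and compositional inversion.

\begin{corollary}\label{cor:counter}
Over every field, there exist a Koszul algebra, a binary ns Koszul operad, and a binary symmetric Koszul operad, all finitely generated, whose series are not differentially algebraic. The ns operad can be taken to be $\cU(\sD)$ for a triple with $h_\cA$, $h_\cL$ and $h_\cN$ rational.
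\end{corollary}

\begin{proof}
Apply Theorem \ref{th:space} to Moore's series. This gives the algebra, and a Koszul triple $\sD$ with $h_\cA,h_\cL,h_\cN$ rational and $h_\cM$ not differentially algebraic. The binary operad $\cU(\sD)$ is Koszul by Theorem \ref{th:main}. By \eqref{eq:coll}, its series $g=\sum_n\dim\cU(\sD)(n)\,t^n$ satisfies
 \[
g=t\,h_\cA(y)+y^2h_\cN(y),\qquad y=t\,h_\cL(y)+y^2h_\cM(y),
 \]
where $y=(\dim E)\,t+O(t^2)$. The first equation shows that $y$ is algebraic over $\mathbb{C}(t,g)$. If $g$ were differentially algebraic, so would be $y$ and its compositional inverse $y^{\langle-1\rangle}$. The second equation gives
 \[
h_\cM(t)=\frac{t-y^{\langle-1\rangle}(t)\,h_\cL(t)}{t^2},
 \]
so $h_\cM$ would be differentially algebraic too, a contradiction. The symmetrisation of $\cU(\sD)$ is a binary symmetric Koszul operad whose exponential generating series is $g$.
\end{proof}

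The coefficients are essential for the last assertion of the corollary. If $\cA$ is generated in weight one and $h_\cA$ is rational, then \eqref{eq:coll} shows that the series of $\cU_{\min}(\cA)$ is rational and that of $\cU_{\max}(\cA)$ is algebraic.

\end{document}
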